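# Black, black-white and reversible pebbling numbers agree up to a logarithmic factor

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose that a DAG of depth $D$ has a black-white pebbling with $s$ pebbles. We show that it has a reversible pebbling with $O(s\log D)$ pebbles and a black pebbling with $O(s\log D/\log\log D)$ pebbles. Both bounds are optimal up to constant factors. The best previous general bounds for $n$-vertex DAGs were $O(s^2\log n)$ and $O(s^2)$, respectively. In particular, the largest possible saving from white pebbles on $n$ vertices is a factor $\Theta(\log n/\log\log n)$, and the largest possible cost of reversibility is a factor $\Theta(\log n)$.

## 1. Introduction

Let $G$ be a finite DAG. Paths are directed, and a single vertex counts as a path. The *depth* of $G$ is the largest number of vertices on a path. Logarithms are to base 2.

Three pebble games model the space needed to evaluate $G$.

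* In the **black game**, a pebble may be placed on a vertex whose immediate predecessors are all pebbled, and may be removed at any time. This models deterministic evaluation.
* In the **reversible game** [Ben89], removing a pebble also requires all predecessors to be pebbled.
* In the **black-white game** [CS76], the black moves are supplemented by white ones. A white pebble may be placed on any empty vertex, and may be removed when all predecessors are pebbled. This models nondeterministic evaluation.

A *pebbling* starts and ends with no pebbles and pebbles every vertex at least once. The least numbers of pebbles needed in the three games satisfy
$$\mathrm{BW}(G)\le \mathrm{Black}(G)\le \mathrm{Rev}(G).$$
The usual variations, such as sliding or leaving a pebble on a unique sink, do not affect our asymptotic statements.

### Previous results

**White pebbles.** Meyer auf der Heide [Mey81] proved $\mathrm{Black}(G)=O(\mathrm{BW}(G)^2)$, the pebbling analogue of Savitch's theorem. Wilber [Wil88] constructed DAGs of size polynomial in $p$ with $\mathrm{BW}=O(p)$ and $\mathrm{Black}=\Omega(p\log p/\log\log p)$. Kalyanasundaram and Schnitger [KS91] obtained $\mathrm{BW}=O(p)$ and $\mathrm{Black}=\Omega(p^2)$, using DAGs of size $2^{O(p\log p)}$. It has remained open whether polynomial size suffices for a quadratic separation; see [Nor12, Nor15].

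**Reversibility.** A black pebbling with $s$ pebbles and $T$ moves can be made reversible with $O(s\log T)$ pebbles [Ben89, Krá04]. The general bound $T\le n^{O(s)}$ then gives $\mathrm{Rev}(G)=O(s^2\log n)$. Chan, Lauria, Nordström and Vinyals [CLNV15] constructed DAGs with $\mathrm{Black}=O(s)$ and $\mathrm{Rev}=\Omega(s\log n)$, leaving open how large the separation can be.

Neither quadratic upper bound says anything once $s\ge\sqrt n$.

**Lower-bound methods.** Bilardi and De Stefani [BD22] bound the black pebbling number from below using *visits*. These are easier to analyze than pebblings because each vertex occurs only once. They ask whether such bounds can always be made tight. They also show that, at bounded degree, their two main rules certify at most $O(\sqrt n)$ and $O(\log n)$ pebbles, whereas $\Omega(n/\log n)$ can be necessary.

### New results

**Theorem 1.** Let $G$ be a DAG of depth at most $D$, where $D\ge16$, with no restriction on degrees. Then
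$$\mathrm{Rev}(G)\le(16\log D+112)\,\mathrm{BW}(G),\tag{1}$$
$$\mathrm{Black}(G)=O\!\left(\frac{\log D}{\log\log D}\right)\mathrm{BW}(G).\tag{2}$$

Taking $D=n$ shows that the separations of [Wil88] and [CLNV15] are optimal up to constant factors. Moreover, a ratio $\mathrm{Black}/\mathrm{BW}=\Omega(p)$ requires depth $2^{\Omega(p\log p)}$. So there is no quadratic separation of polynomial size, and the graphs of [KS91] have optimal size up to the constant in the exponent.

We also determine the worst case for every combination of space and depth.

**Theorem 2.** For $s\ge3$ and $D\ge16$, among DAGs of depth at most $D$ with $\mathrm{BW}(G)\le s$,
$$\max \mathrm{Rev}(G)=\Theta(s\log D),\qquad 
\max \mathrm{Black}(G)=\Theta\!\left(s\cdot\min\Big\{s,\frac{\log D}{\log\log D}\Big\}\right).$$

Section 7 gives two further consequences. A lower-bound method in which each vertex is used only once is tight within $O(\log D)$ on every DAG. Also, tree-like resolution simulates the clause space of any resolution refutation with an overhead logarithmic in its depth.

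### Method

The standard simulation does a binary search over the moves of a pebbling, of which there may be exponentially many. We search instead along a family of $\ell$ disjoint paths that keep $\ell$ pebbles occupied. These paths have only $O(\ell D)$ vertices, and each search step costs $O(\ell)$ pebbles. The search ends either by removing $\ell$ pebbles from the problem or by finding $2\ell$ such paths.

This idea is inspired by the theorem of Hatzel, Joret, Micek, Pilipczuk, Ueckerdt and Walczak [HJM+23] that bounds treedepth in terms of pathwidth and the longest undirected path. Their theorem does not apply here, because we control only directed paths. We therefore use directed cuts, which need not disconnect the graph, in place of their linked path decompositions.

For (2), we replace binary search by a multiway search that exploits the free removal of pebbles. As in [Mey81], some of its recursive calls are paid for by a decrease in width.

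## 2. Preliminaries

### Unfolding a pebbling

Fix a black-white pebbling of $G$ with $\mathrm{BW}(G)$ pebbles, and index its configurations by consecutive integers, called *times*. Define a graph $H$ with one vertex $x$ for each pebble placement. Let $\pi(x)$ be the vertex of $G$ that receives this pebble.

The *lifetime* of $x$ is the interval of times during which the pebble is present. We call $x$ *alive* at these times and *born* at the first of them. Let $X_t$ be the set of vertices alive at time $t\in\mathbb Z$.

Let $\tau(x)$ be the first time in the lifetime of $x$ if its pebble is black, and the last time if it is white. At time $\tau(x)$, every predecessor of $\pi(x)$ carries a pebble. Draw an edge to $x$ from each of the corresponding vertices of $H$.

The map $\pi$ is onto, and it maps the predecessors of $x$ bijectively to those of $\pi(x)$. Hence $H$ is a DAG of depth at most $D$. For $U\subseteq V(H)$, define its *width* by
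$$w(U)=\max_t|U\cap X_t|.$$
Thus $w(V(H))\le \mathrm{BW}(G)$.

Let $\mathrm{blk}(U)$ be the least $q$ with the following property. For every $t$, some sequence of black moves in the induced subgraph $H[U]$, using at most $q$ pebbles, leads from the empty configuration to one containing $U\cap X_t$. Define $\mathrm{rev}(U)$ in the same way using reversible moves.

Applying $\pi$ to the configurations of a legal black or reversible sequence on $H$ gives a legal sequence of the same kind on $G$. Indeed, the image changes only when the first copy of a vertex is pebbled or the last copy is unpebbled. Any predecessors required for that move are then present in the image. Reaching each $X_t$ in turn and clearing the graph afterwards gives
$$\mathrm{Black}(G)\le\mathrm{blk}(V(H)),\qquad \mathrm{Rev}(G)\le\mathrm{rev}(V(H)).\tag{3}$$

### Deletions and cones

Let $\mathrm{cone}_U(t)$ be the set of vertices that have a path in $H[U]$ to $U\cap X_t$. Call a real-valued function $\varphi$ on subsets of $V(H)$ *admissible* if $\varphi(\emptyset)=0$ and, for all $U$ and $C$,
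$$\varphi(U)\le |C|+\varphi(U\setminus C),\tag{Del}$$
$$\varphi(U)\le\max_t\varphi(\mathrm{cone}_U(t)).\tag{Cone}$$

The next lemma is essentially the recursion behind the Dymond–Tompa game [DT85, Cha13].

**Lemma 3.** The functions $\mathrm{blk}$ and $\mathrm{rev}$ are admissible. If $\varphi$ is admissible and $c\ge0$, then $\varphi-cw$ is admissible.

*Proof.* The set $\mathrm{cone}_U(t)$ contains $U\cap X_t$ and is closed under taking predecessors in $U$. Moves that are legal in this cone are therefore legal in $H[U]$. This proves (Cone).

For (Del), it suffices to take $C=\{u\}$ with $u\in U$. Take an optimal sequence in $H[U\setminus\{u\}]$ for the time $\tau(u)$, and retain only the moves on proper ancestors of $u$ in $H[U]$. By acyclicity, none of these vertices has $u$ as a predecessor. The retained sequence is thus legal in $H[U]$, and it ends with all predecessors of $u$ in $U$ pebbled.

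Now pebble $u$ and remove the other pebbles. In the reversible game, do this by running the retained sequence backwards. While $u$ stays pebbled, any legal sequence in $H[U\setminus\{u\}]$ is legal in $H[U]$. This proves (Del).

The last assertion follows because $w$ does not increase on passing to subsets. ∎

### Fences and frames

Adjacent vertices of $H$ have intersecting lifetimes. Hence the union of the lifetimes along a path is an interval. The path *crosses* a time interval $J$ if this union contains $J$.

A *fence for $J$ in $U$* is a set $F\subseteq U$ that meets every path in $H[U]$ crossing $J$, and each of whose vertices is alive at some time in $J$. If $U'\subseteq U$ and $J'\supseteq J$, then $F\cap U'$ is a fence for $J'$ in $U'$.

**Lemma 4.** If $H[U]$ does not contain $k$ vertex-disjoint paths crossing $J$, then $J$ has a fence in $U$ of size at most $2(k-1)$.

*Proof.* Write $J=[t_0,t_1]$, and let $U_J$ consist of the vertices of $U$ alive at some time in $J$. A minimal path crossing $J$ runs from $X_{t_0}$ to $X_{t_1}$, or from $X_{t_1}$ to $X_{t_0}$.

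Such a path lies in $U_J$. Suppose, for example, that it contains a vertex $x$ whose lifetime ends before $t_0$. Take the subpath between $x$ and a vertex of $X_{t_1}$, and omit $x$. The result still crosses $J$, contradicting minimality.

Apply Menger's theorem in $H[U_J]$ once for each direction. This gives two sets of size at most $k-1$ whose union is a fence. ∎

We repeatedly use the following immediate consequence of the definition.

**Confinement.** Let $F$ be a fence for $J$ in $U$, and let $U'\subseteq U\setminus F$. If $t$ is before $J$, then no vertex of $\mathrm{cone}_{U'}(t)$ is alive after $J$. The same holds with "before" and "after" exchanged.

A set *lives in* $J$ if the entire lifetime of each of its vertices is contained in $J$. A *$k$-frame* for $U$ is a sequence of consecutive disjoint time intervals $B_1,\dots,B_M$, called *blocks*, such that:

* $U$ lives in their union;
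* each block has a fence in $U$ of size at most $2k$.

Merging consecutive blocks gives another $k$-frame. If a subset of $U$ lives in a run of consecutive blocks, that run is a $k$-frame for the subset.

A subset of $U$ is *local* if it lives in at most three consecutive blocks. In particular, the empty set is local.

## 3. The doubling argument

Say that $\varphi$ has *search cost* $K\ge0$ if the following holds for every integer $k\ge1$. Whenever $U$ has a $k$-frame with at most $37D$ blocks, there is a local subset $U'\subseteq U$ with
$$\varphi(U)\le kK+\varphi(U').$$

**Proposition 5.** If $\varphi$ is admissible and has search cost $K$, then $\varphi(U)\le(4K+12)\,w(U)$ for all $U$.

*Proof.* Put $a=2K+6$. For integers $1\le\ell\le s$, call $U$ *$(s,\ell)$-covered* if $w(U)\le s$ and there is a set $Z\subseteq U$ with
$$|Z|\le6\ell D,\qquad w(U\setminus Z)\le s-\ell.$$
We prove two statements:

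* **(A)** If $w(U)\le s$, then $\varphi(U)\le2as$.
* **(B)** If $U$ is $(s,\ell)$-covered, then $\varphi(U)\le a(2s-\ell)$.

We use induction on $s$. For each $s$, we first prove (B) by downward induction on $\ell$ and then deduce (A). Both statements are trivial for $U=\emptyset$, which includes the case $s=0$.

**Deducing (A) from (B).** Consider a nonempty cone $Q=\mathrm{cone}_U(t)$. Choose a vertex of $Q$ whose lifetime starts earliest and one whose lifetime ends latest. Take a path in $Q$ from each of them to $X_t$.

These two paths have at most $2D$ vertices, and together they meet every nonempty set $Q\cap X_{t'}$. Thus $Q$ is $(s,1)$-covered. Now (A) follows from (B) and (Cone).

**Proving (B).** Let $Z$ witness that $U$ is $(s,\ell)$-covered, and put $k=2\ell$.

Starting at the earliest birth in $U$, divide time greedily into intervals called *atoms*. The atom starting at $t_0$ ends at the first $t_1\ge t_0$ for which $H[U]$ does not contain $k$ disjoint paths crossing $[t_0,t_1]$. Such a time exists because $X_t$ is eventually empty. Stop when the atoms cover all lifetimes in $U$. By Lemma 4, they form a $k$-frame.

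For an atom $I=[t_0,t_1]$, let $Z_I$ consist of:

* the vertices of $k$ disjoint paths in $H[U]$ crossing $[t_0,t_1-1]$, if $t_1>t_0$;
* any $\min\{k,|U\cap X_{t_1}|\}$ vertices of $U\cap X_{t_1}$.

Then
$$|Z_I|\le2kD,\qquad |(U\setminus Z_I)\cap X_t|\le\max\{s-k,0\}\quad\text{for all }t\in I.\tag{4}$$

There may be very many atoms, so we merge most of them. Order $Z$ by birth time. *Mark* the atoms in which the $\ell$-th, $2\ell$-th, $3\ell$-th, … vertices of $Z$ are born. At most $6D$ atoms are marked. Fewer than $\ell$ vertices of $Z$ are born in any run of consecutive unmarked atoms.

Make each atom within distance two of a marked atom a block by itself. Merge each maximal run of remaining atoms into one block. This gives a $k$-frame with at most $30D+(6D+1)\le37D$ blocks. By hypothesis, there is a set $U'\subseteq U$, living in at most three consecutive blocks, such that
$$\varphi(U)\le2\ell K+\varphi(U').\tag{5}$$

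*Case 1: none of these blocks contains a marked atom.* Every vertex of $U'$ is born in these blocks, so $|Z\cap U'|<\ell$. Also, $w(U'\setminus Z)\le s-\ell$. By (5), (Del), and (A) for $s-\ell$,
$$\varphi(U)\le2\ell K+\ell+2a(s-\ell)\le a(2s-\ell).$$

*Case 2: one of these blocks is a marked atom.* Then each of these blocks is a single atom.

Suppose first that $k\le s$. Intersect the union of their sets $Z_I$ with $U'$. By (4), the result has at most $6kD$ vertices and witnesses that $U'$ is $(s,k)$-covered. By (5) and (B) for $k=2\ell$,
$$\varphi(U)\le2\ell K+a(2s-2\ell)\le a(2s-\ell).$$

Suppose instead that $k>s$. No interval is crossed by $k$ disjoint paths in $H[U]$, so every atom is a single time. Hence $|U'|\le3s<6\ell$. By (5) and (Del),
$$\varphi(U)\le2\ell K+6\ell=a\ell\le a(2s-\ell).\qquad∎$$

## 4. Reversible pebbling

**Lemma 6.** Every admissible function has search cost $4\lceil\log(37D)\rceil$.

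*Proof.* Suppose that $U$ has a $k$-frame with $M\ge4$ blocks. Put $i=\lfloor M/2\rfloor$, and delete fences for $B_i$ and $B_{i+1}$. This deletes at most $4k$ vertices.

By confinement, a cone of the remaining set at a time in $B_1\cup\dots\cup B_i$ lives in $B_1\cup\dots\cup B_{i+1}$. A cone at a time in $B_{i+1}\cup\dots\cup B_M$ lives in $B_i\cup\dots\cup B_M$. All other cones are empty.

Thus (Del) and (Cone) give a subset $U'$ with $\varphi(U)\le4k+\varphi(U')$ that lives in $M'$ consecutive blocks, where
$$M'-2\le\lceil(M-2)/2\rceil.$$
After at most $\lceil\log M\rceil$ repetitions, at most three blocks remain. ∎

**Proof of (1).** Apply Proposition 5 and Lemma 6 to $\mathrm{rev}$. By (3),
$$\mathrm{Rev}(G)\le\big(16\lceil\log(37D)\rceil+12\big)\mathrm{BW}(G)\le(16\log D+112)\,\mathrm{BW}(G).\qquad∎$$

## 5. Black pebbling

Deleting the fences of $m$ blocks costs $O(mk)$ pebbles. In the black game, $O(k)$ pebbles suffice either to achieve the same localization or to reduce the width by $k/m$.

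**Lemma 7.** Suppose that $U$ has a $k$-frame with at most $m$ blocks. Then there is a subset $U'\subseteq U$ such that
$$\mathrm{blk}(U)\le80k+\mathrm{blk}(U'),$$
and either $U'$ is local or $w(U')\le w(U)-k/m$.

*Proof.* Let the blocks be $B_1,\dots,B_M$, with fences $F_1,\dots,F_M$ of size at most $2k$. For other indices $j$, put $F_j=\emptyset$. Confinement statements about blocks outside the frame hold trivially, since $U$ lives in the frame.

Put $s=w(U)$ and $h=\lceil k/m\rceil$. Let $\beta$ be the maximum of $\mathrm{blk}(U')$ over all $U'\subseteq U$ that are local or have width at most $s-h$. It suffices to prove $\mathrm{blk}(U)\le80k+\beta$.

Call $Q\subseteq U$ *light on $B_j$* if $|Q\cap X_t|\le\max\{s-h,0\}$ for every $t\in B_j$.

**Step 1: sets that are light almost everywhere.** We claim that if $Q$ is light on all but at most seven blocks, then
$$\mathrm{blk}(Q)\le70k+\beta.\tag{6}$$

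Call the indices of those blocks *exceptional*. Delete $F_j$ for every $j$ within distance two of an exceptional index. This deletes at most $35\cdot2k=70k$ vertices. Consider a cone of the remaining set at a time in $B_j$.

If $j$ is within distance one of an exceptional index, then $F_{j-1}$ and $F_{j+1}$ have been deleted. By confinement, the cone is local.

Otherwise, a block whose fence has been deleted lies strictly between $B_j$ and each exceptional block. No vertex of the cone is then alive in an exceptional block. So the cone is empty or has width at most $s-h$.

In both cases the cone has cost at most $\beta$. Now (Del) and (Cone) give (6).

**Step 2: thresholds and guards.** Identify the vertices of $U$ with $1,\dots,|U|$ so that every edge goes from a smaller vertex to a larger one. Let $\sigma_j$ be the largest $\sigma\ge1$ for which $\{x\in U:x\ge\sigma\}$ contains $h$ disjoint paths crossing $B_j$. If there is no such $\sigma$, put $\sigma_j=0$. These paths occupy at least $h$ vertices at each time of $B_j$, so
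$$\{x\in U:x<\sigma_j\}\text{ is light on }B_j.\tag{7}$$

By Lemma 4, $B_j$ has a fence $C_j$ in $\{x\in U:x>\sigma_j\}$ of size at most $2(h-1)\le2k/m$. Put
$$W=U\setminus(C_1\cup\dots\cup C_M).$$
By (Del), $\mathrm{blk}(U)\le2k+\mathrm{blk}(W)$. Vertices increase along paths, so
$$\text{every path in }H[W]\text{ crossing }B_j\text{ starts at a vertex}\le\sigma_j.\tag{8}$$

For $1\le j\le M$, define two *guards*, each of size at most $2k$:
$$Y_j^-=\{x\in F_{j-1}\cap W:x\le\sigma_j\},\qquad Y_j^+=\{x\in F_{j+1}\cap W:x\le\sigma_j\}.$$

*Claim.* If $t$ is before $B_j$, then no vertex of $\mathrm{cone}_{W\setminus Y_j^+}(t)$ is alive after $B_{j+1}$. If $t$ is after $B_j$, then no vertex of $\mathrm{cone}_{W\setminus Y_j^-}(t)$ is alive before $B_{j-1}$.

For the first assertion, consider a path in $H[W]$ from a vertex $x$ alive after $B_{j+1}$ to a vertex $y\in X_t$. Let $z$ be the last vertex of the path that is alive at some time after $B_j$. The subpath from $z$ to $y$ crosses $B_j$, so $z\le\sigma_j$ by (8).

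The vertex $z$ is also alive at some time before $B_{j+1}$, because either $z=y$ or its lifetime meets that of the next vertex. Therefore the subpath from $x$ to $z$ crosses $B_{j+1}$ and contains a vertex of $F_{j+1}$. This vertex is at most $z$, so it belongs to $Y_j^+$. This proves the first assertion. The second follows by the same argument with time reversed.

**Step 3: moving the guards inward.** Fix a time $t\in B_c$. We show how to pebble $W\cap X_t$ in $H[W]$.

We maintain indices $\lambda<c<\rho$ and keep $Y_\lambda^-\cup Y_\rho^+$ pebbled. Initially $\lambda=-1$ and $\rho=M+2$, and both guards are defined to be empty. At any stage, write
$$W'=W\setminus(Y_\lambda^-\cup Y_\rho^+),\qquad E=\{j:\lambda+2\le j\le\rho-2,\ j\ne c\}.$$
By the claim, a cone of $W'$ at a time in a block with index strictly between $\lambda$ and $\rho$ lives in the blocks with indices $\lambda-1,\dots,\rho+1$. Each of these indices belongs to $E$ or is one of
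$$\lambda-1,\ \lambda,\ \lambda+1,\ c,\ \rho-1,\ \rho,\ \rho+1.\tag{9}$$

Suppose that $E\ne\emptyset$, and choose $j\in E$ minimizing $\sigma_j$. Assume $j>c$. The case $j<c$ is symmetric and uses $Y_j^-$.

We pebble the vertices $y\in Y_j^+\cap W'$ one at a time, keeping each of them pebbled. Let $Q_y$ be the set of ancestors of $y$ in $H[W']$, including $y$. The vertex $y$ is alive at some time in $B_{j+1}$, and $\lambda<j+1<\rho$. Hence $Q_y$ lives in the blocks with indices $\lambda-1,\dots,\rho+1$.

Every vertex of $Q_y$ is at most $\sigma_j$. By (7) and the choice of $j$, the set $Q_y\setminus\{\sigma_j\}$ is light on every block indexed by $E$. It is therefore light on every block except possibly the seven in (9). By (Del) and (6),
$$\mathrm{blk}(Q_y)\le1+70k+\beta.$$

Moves that are legal in $H[Q_y]$ are legal in $H[W]$ while the two current guards stay pebbled. So we can pebble $y$ with at most $1+70k+\beta$ additional pebbles, and then remove those additional pebbles other than the one on $y$.

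Once all of $Y_j^+$ is pebbled, replace $\rho$ by $j$ and remove all pebbles outside the two new guards. This decreases $\rho-\lambda$, so eventually $E$ is empty.

At that point, $\mathrm{cone}_{W'}(t)$ lives in the blocks listed in (9). By (6), we can pebble $W'\cap X_t$ with $70k+\beta$ additional pebbles. Together with the guards, this covers $W\cap X_t$.

At most three guards are kept at any time. Hence
$$\mathrm{blk}(U)\le2k+6k+1+70k+\beta\le80k+\beta.\qquad∎$$

**Lemma 8.** For every integer $m\ge12$, the function $\varphi=\mathrm{blk}-80m\,w$ is admissible and has search cost
$$80\left\lceil\frac{\log(37D)}{\log(m/6)}\right\rceil.$$

*Proof.* Admissibility follows from Lemma 3. Suppose that $U$ has a $k$-frame with $M\ge4$ blocks. Merge them into at most $m$ groups, each consisting of at most $\lceil M/m\rceil$ consecutive blocks. Apply Lemma 7 to the merged frame to obtain $U'$.

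If $w(U')\le w(U)-k/m$, then
$$\varphi(U)\le80k+\mathrm{blk}(U')-80m\big(w(U')+k/m\big)=\varphi(U').$$
We replace $U$ by its proper subset $U'$ at no cost and keep the original blocks.

Otherwise, $\varphi(U)\le80k+\varphi(U')$, and $U'$ lives in at most
$$3\lceil M/m\rceil\le\max\{3,6M/m\}$$
consecutive original blocks. We replace $U$ by $U'$ and keep only those blocks.

Repeat until at most three blocks remain. Steps of the first kind occur only finitely often. Steps of the second kind occur at most $\lceil\log M/\log(m/6)\rceil$ times. ∎

**Proof of (2).** Proposition 5, Lemma 8 and (3) give
$$\mathrm{Black}(G)\le\left(80m+320\left\lceil\frac{\log(37D)}{\log(m/6)}\right\rceil+12\right)\mathrm{BW}(G).$$
Take $m=6\lceil\sqrt{\log(37D)}\rceil$. The factor in parentheses is then $O(\log D/\log\log D)$. This completes the proof of Theorem 1. ∎

## 6. Optimality

**Proof of Theorem 2.** The upper bounds follow from Theorem 1 and the bound $\mathrm{Black}=O(\mathrm{BW}^2)$ of [Mey81]. For the lower bounds, we scale up known examples.

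Given a DAG $G$ and an integer $q\ge1$, construct $G^{(q)}$ as follows. Replace each vertex by $q$ copies and each edge by all $q^2$ corresponding edges. For each original vertex, add a sink whose predecessors are its $q$ copies. The depth increases by one. Simulating each move on all copies gives
$$\mathrm{BW}(G^{(q)})\le q\,\mathrm{BW}(G)+1.$$

Conversely, take a black or reversible pebbling of $G^{(q)}$. Regard an original vertex as pebbled exactly when all its copies are pebbled. This gives a legal sequence of the same kind on $G$, and the added sinks ensure that every vertex is pebbled at some time. Thus
$$\mathrm{Black}(G^{(q)})\ge q\,\mathrm{Black}(G),\qquad \mathrm{Rev}(G^{(q)})\ge q\,\mathrm{Rev}(G).$$

A path on $D-1$ vertices has $\mathrm{BW}=2$ and $\mathrm{Rev}=\Omega(\log D)$ [LTV98]. Taking $q=\lfloor(s-1)/2\rfloor$ proves the first lower bound.

For the second, let $p=\lfloor\varepsilon\min\{s,\log D/\log\log D\}\rfloor$ for a sufficiently small constant $\varepsilon>0$. If $p<2$, a vertex with $s-1$ source predecessors suffices.

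Otherwise, take the DAG $G_p$ of [KS91]. It has $\mathrm{BW}(G_p)=O(p)$, $\mathrm{Black}(G_p)=\Omega(p^2)$ and size $2^{O(p\log p)}$; see also [Nor12]. By the choice of $\varepsilon$, its depth is at most $D-1$ and $\mathrm{BW}(G_p)\le s-1$. With $q=\lfloor(s-1)/\mathrm{BW}(G_p)\rfloor=\Omega(s/p)$, we obtain $\mathrm{Black}(G_p^{(q)})=\Omega(sp)$. ∎

## 7. Consequences

### A lower-bound method that is always nearly tight

Let $G$ have a single sink. Its vertices carry hidden labels, true or false, and the sink is false. Let $\mathrm{RM}(G)$ be the number of adaptive vertex queries needed, in the worst case, to find a false vertex whose predecessors are all true. This is the Raz–McKenzie game. Chan [Cha13] proved that its value equals the reversible pebbling number, up to an additive constant depending on conventions. Theorem 1 therefore gives the following.

**Corollary 9.** For every single-sink DAG $G$ of depth at most $D$, where $D\ge16$,
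$$\Omega\!\left(\frac{\mathrm{RM}(G)}{\log D}\right)\le\mathrm{BW}(G)\le\mathrm{Black}(G)\le\mathrm{RM}(G)+O(1).$$

For a DAG with several sinks, take the maximum over the ancestor subgraphs of its sinks.

Each vertex is queried at most once. An adversary argument for this game therefore needs no analysis of recomputation, which is also the advantage of the visits of [BD22]. Corollary 9 shows that such an argument always reaches the pebbling number within a logarithmic factor. We do not settle the narrower question of whether visit rules themselves can achieve this.

### Space in resolution

Let $\mathrm{TreeCS}(F)$ be the least clause space of a tree-like resolution refutation of a CNF formula $F$. Torán and Wörz [TW21] proved that $\mathrm{TreeCS}(F)=O(s\log T)$ if $F$ has a refutation with clause space $s$ and $T$ steps. We can replace the number of steps by the depth, which may be exponentially smaller.

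**Corollary 10.** If $F$ has a resolution refutation with clause space $s$ whose DAG has depth at most $D$, where $D\ge2$, then $\mathrm{TreeCS}(F)=O(s\log D)$. In particular, for formulas with $N\ge2$ variables, tree-like clause space is at most $O(\log N)$ times the clause space of regular resolution.

*Proof.* The DAG $G$ of the refutation satisfies $\mathrm{Black}(G)\le s$. It is known that $\mathrm{TreeCS}(F)\le\mathrm{Rev}(G)+O(1)$ for every refutation DAG $G$ of $F$ [TW21, JT26]. Apply (1). For the last statement, a regular refutation resolves each variable at most once along a path, so its depth is at most $N+1$. ∎

For an $n$-vertex DAG $G$ of bounded in-degree, the XOR-substituted pebbling formula has clause space $\Omega(\mathrm{BW}(G))$ [BN11] and tree-like clause space $\Theta(\mathrm{Rev}(G))$ [TW21]. By (1), these two measures differ by a factor of at most $O(\log n)$. The logarithmic separations obtained from these formulas in [TW21] are therefore the best that this class can give.
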